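\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{strategy}[theorem]{Strategy}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Alt}{\mathfrak{A}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Hyperbolic $\Q$-homology planes via free quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14R05; Secondary: 32Q45, 14F35, 14G05}
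\keywords{$\Q$-homology planes, aspherical varieties, Kobayashi hyperbolicity, integral points}

\begin{abstract}
We construct three smooth affine surfaces which have the rational homology of a point and are nevertheless complete Kobayashi hyperbolic, arithmetically hyperbolic, and aspherical with infinite fundamental group. Two of them are covered by the bidisc, and we prove that no other $\Q$-homology plane is covered by a bounded symmetric domain. More generally, a $\Q$-acyclic smooth affine variety covered by such a domain exists precisely in even dimensions, with finitely many homotopy types in each. With integer coefficients we rule out these varieties up to dimension five. The existence of a non-contractible aspherical $\Z$-homology plane remains open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Acyclicity and hyperbolicity}

For a ring $R$, an \emph{$R$-homology plane} is a smooth complex affine surface with the same $R$-homology as a point. Ramanujam \cite{Ram} found that even a contractible surface need not be the affine plane, and many homology planes of log general type are now known. These show some signs of hyperbolicity. For instance, they contain no affine line \cite{Zai,MT,GM}. On the other hand, the standard construction, which cuts cycles in an arrangement of plane curves by repeated blowing up \cite{tDP}, leaves a copy of $\C^*$ on the surface. One is led to ask whether trivial homology is compatible with the usual features of negative curvature.

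\begin{question}\label{q:main}
Can a non-contractible $\Q$-homology plane be aspherical? Can a $\Q$-homology plane be Kobayashi hyperbolic?
\end{question}

Using the classification of Gurjar, Gurjar and Hajra \cite{GGH}, Biswas and Hajra gave a negative answer to the first question for surfaces not of log general type \cite[Proposition 7.1]{BH}. They left the case of log general type open, and asked explicitly for an example with integer coefficients \cite[Question 7.5]{BH}.

\subsection{Main results}

We answer both parts of Question \ref{q:main} affirmatively.

\begin{theorem}[see Theorems \ref{thm:two} and \ref{thm:third}]\label{intro:exist}
There are three pairwise non-isomorphic $\Q$-homology planes $S_2$, $S_3$ and $T$ of log general type, defined over $\overline{\Q}$, each of which is
\begin{enumerate}
\item aspherical, with infinite fundamental group;
\item complete Kobayashi hyperbolic;
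\item arithmetically hyperbolic.
\end{enumerate}
Moreover, $S_p$ is $\Z[1/p]$-acyclic.
\end{theorem}

In particular, for every field $k$ there is an aspherical hyperbolic $k$-homology plane. So no argument that only uses acyclicity over one field can exclude such surfaces over $\Z$.

Call a smooth variety \emph{locally symmetric} if its universal cover is biholomorphic to a bounded symmetric domain. The surfaces $S_2$ and $S_3$ are locally symmetric, and this characterizes them.

\begin{theorem}[see Theorem \ref{thm:class}]\label{intro:class}
Up to isomorphism, $S_2$ and $S_3$ are the only locally symmetric $\Q$-homology planes.
\end{theorem}

In arbitrary dimension we have the following.

\begin{theorem}[see Corollary \ref{cor:dim} and Theorem \ref{thm:higher}]\label{intro:higher}
Let $n\geq1$, and consider the locally symmetric $\Q$-acyclic smooth affine varieties of dimension $n$.
\begin{enumerate}
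\item If $n$ is odd, there are none.
\item If $n$ is even, they are covered by the polydisc and fall into finitely many homotopy types. At least $3^{n(n-2)/2}/(2^n n!)$ of them are pairwise non-isomorphic.
\item If $n\leq5$, none of them is $\Z$-acyclic.
\end{enumerate}
\end{theorem}

Part (3) answers \cite[Question 7.5]{BH} negatively for locally symmetric surfaces. We do not settle that question in general. Nor do we decide whether a contractible smooth affine variety can be Kobayashi hyperbolic.

\subsection{Removing orbifold points}

The only $\Q$-acyclic smooth curve is $\A^1$. It becomes hyperbolic after adding two suitable orbifold points, and this does not change its rational homology. The difficulty is to return to manifolds without creating homology.

\begin{strategy}\label{strategy}
We proceed in three steps.
\begin{enumerate}
\item Choose a Galois cover $Y\to\A^1$, with group $G$, such that $Y$ is hyperbolic.
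\item Choose a $G$-equivariant bundle $Z\to Y$ of hyperbolic affine curves such that the stabilizer of each point of $Y$ acts freely on its fiber.
\item Arrange that $Z/G$ has first Betti number zero and Euler characteristic one.
\end{enumerate}
\end{strategy}

\begin{example}\label{ex:intro}
Let $Y\subset\A^2$ be the curve $s^3+t^3=1$, and let $\zeta=e^{2\pi i/3}$. Let $(j,k)\in G=(\Z/3)^2$ act on $Y\times Y$ by
\[
(s,t,s',t')\longmapsto(\zeta^js,\ \zeta^kt,\ \zeta^{j+k}s',\ \zeta^{j-k}t').
\]
This element has a fixed point on the first factor only if $jk=0$, and on the second only if $j=\pm k$. Hence the action is free. The quotient has Euler characteristic $(-3)^2/9=1$. Its first Betti number vanishes because $Y/G\cong\A^1$ for both actions. Being an affine surface, it is therefore $\Q$-acyclic. This is the surface $S_3$.
\end{example}

The third step is very restrictive. A divisibility argument shows that only four orbifold signatures can occur, in any dimension. This reduces Theorem \ref{intro:class} to a problem about groups of order at most $72$, which we solve by hand.

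\subsection{Previous work} We indicate where the ingredients come from.

\begin{enumerate}
\item Free diagonal quotients of products of projective curves go back to Beauville \cite{Bea}, and their general theory is due to Catanese \cite{Cat}. Bauer, Catanese and Grunewald \cite{BCG} classified those with $p_g=q=0$. Our disjoint generating systems, and the distinction between actions that do or do not exchange the factors, are taken from that theory. Theorem \ref{intro:class} is an affine counterpart of \cite{BCG}. The difference is that we allow fixed points at infinity.

\item Pe{\l}ka \cite{Pel} classified the $\Q$-homology planes of log general type that satisfy Palka's Negativity Conjecture \cite{Pal}. The surfaces $S_2$ and $S_3$ are not in his list, because they violate that conjecture (Remark \ref{rem:neg}).

\item The triangular matrices of Section \ref{sec:higher} are modeled on those that define real Bott manifolds \cite{KM}.

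\item Our arithmetic statements rest on the theorems of Siegel and Chevalley--Weil \cite{Ser}, and need no new Diophantine input.
\end{enumerate}

\subsection{Conventions}

Varieties are irreducible, complex and of positive dimension. We write $e(X)$ for the Euler characteristic of $X(\C)$, and $\HH$ for the upper half plane. A variety over $\overline{\Q}$ is \emph{arithmetically hyperbolic} if its finite type models have finitely many points over every ring of $S$-integers of every number field. The symmetric and alternating groups are denoted by $\Sym_n$ and $\Alt_n$.

\section{Preliminaries}

\subsection{Finite \'etale covers}

\begin{lemma}\label{lem:acyclic}
Let $X$ be a smooth affine variety.
\begin{enumerate}
\item If $\dim X=2$, $b_1(X)=0$ and $e(X)=1$, then $X$ is $\Q$-acyclic.
\item Suppose that $X=Z/G$, where the finite group $G$ acts freely and $H_*(Z,\Z)$ is torsion-free. If $X$ is $\Q$-acyclic, then it is $\Z[1/|G|]$-acyclic.
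\end{enumerate}
\end{lemma}

\begin{proof}
An affine surface has no homology above degree two \cite{AF}, which gives (1). In (2), the transfer embeds $H_*(X,\Z[1/|G|])$ in the torsion-free group $H_*(Z,\Z[1/|G|])$.
\end{proof}

\begin{lemma}\label{lem:hyp}
Let $X$ be a smooth variety over $\overline{\Q}$. Suppose that $X$ has a finite \'etale cover in common with either $M_{0,5}$ or a product of smooth affine curves of negative Euler characteristic. Then $X$ is of log general type and has properties \textup{(1)--(3)} of Theorem \ref{intro:exist}.
\end{lemma}

\begin{proof}
All of these properties pass up and down finite \'etale covers. This is clear for (1). For (2) see \cite[Theorem 3.2.8]{Kob}, for the logarithmic Kodaira dimension see \cite[Chapter 11]{Iit}, and for (3) use the Chevalley--Weil theorem.

They hold for products of curves as in the statement, by uniformization and Siegel's theorem. Put $U=\PP^1\setminus\{0,1,\infty\}$. The surface $M_{0,5}$ is the complement of the diagonal in $U^2$, so it is of log general type. It is a fiber bundle over $U$ with aspherical fibers, which gives (1). Finally, $(x,y)\mapsto(x,y,x/y)$ is a closed embedding of $M_{0,5}$ in $U^3$, which gives (2) and (3).
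\end{proof}

\subsection{Orbifold lines}

Let $\Lambda\subset\Aut(\HH)$ be a lattice with $\HH/\Lambda\cong\C$. Its \emph{signature} $(m_1,\dots,m_k)$ lists the orders of its orbifold points. Then
\[
\Lambda\cong\Z/m_1*\dots*\Z/m_k,
\]
and the elements with a fixed point on $\HH$ are the conjugates of powers of the $k$ generators. We put
\[
e(\Lambda)=1-\sum_j\Bigl(1-\frac1{m_j}\Bigr)<0,
\qquad L(\Lambda)=\operatorname{lcm}(m_1,\dots,m_k).
\]
Every signature with $e<0$ occurs. When $k=2$ the orbifold points can be placed at $0$ and $1$, so the signature determines $\Lambda$ up to conjugacy.

\begin{lemma}\label{lem:sign}
The positive integer $L(\Lambda)|e(\Lambda)|$ equals $1$ exactly for the signatures
\[
(2,2,2),\quad(3,3),\quad(2,4),\quad(2,3),
\]
for which $L(\Lambda)=2,3,4,6$ respectively.
\end{lemma}

\begin{proof}
If $k\geq3$, then $|e|\geq1/2$ and $L\geq2$, with both equalities only for $(2,2,2)$. If $k=2$ and $m_1,m_2\geq3$, then $|e|\geq1/3$ and $L\geq3$, with both equalities only for $(3,3)$. For the signature $(2,m)$, the product $L|e|$ is $m-2$ when $m$ is odd and $m/2-1$ when $m$ is even.
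\end{proof}

We call these four signatures \emph{minimal}.

\begin{definition}
A \emph{system} of type $(m_1,\dots,m_k)$ in a finite group $G$ is a generating tuple $\mathbf g=(g_1,\dots,g_k)$ in which $g_j$ has order $m_j$. Let $\Sigma(\mathbf g)$ be the union of all conjugates of the subgroups $\langle g_j\rangle$. Two systems $\mathbf g,\mathbf g'$ are \emph{disjoint} if $\Sigma(\mathbf g)\cap\Sigma(\mathbf g')=\{1\}$.
\end{definition}

Once $\Lambda$ and its generators are fixed, a system is the same as a surjection $\rho\colon\Lambda\to G$ with torsion-free kernel. The affine curve $Y_{\mathbf g}=\HH/\ker\rho$ has a faithful action of $G$, with
\[
Y_{\mathbf g}/G\cong\A^1,\qquad e(Y_{\mathbf g})=|G|\,e(\Lambda).
\]
The elements having a fixed point on $Y_{\mathbf g}$ are those of $\Sigma(\mathbf g)$. If the branch points are algebraic, then the curve and the action are defined over $\overline{\Q}$.

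\section{Two quotients of products of curves}

\begin{proposition}\label{prop:product}
Let $\mathbf g,\mathbf g'$ be disjoint systems in $G$ whose types are minimal signatures, and suppose that $|G|=L(\Lambda)L(\Lambda')$. Then the diagonal quotient
\[
S(\mathbf g,\mathbf g')=(Y_{\mathbf g}\times Y_{\mathbf g'})/G
\]
is a $\Z[1/|G|]$-homology plane with universal cover $\HH^2$. Its first integral homology group is nonzero.
\end{proposition}

\begin{proof}
The action is free because the systems are disjoint. The quotient has Euler characteristic $|G|\,e(\Lambda)e(\Lambda')=1$, and its first rational cohomology group is
\[
H^1(Y_{\mathbf g},\Q)^G\oplus H^1(Y_{\mathbf g'},\Q)^G=H^1(\A^1,\Q)^{\oplus2}=0.
\]
So Lemma \ref{lem:acyclic} applies. The fundamental group is the fiber product $\Lambda\times_G\Lambda'$. It surjects onto $\Lambda$, whose abelianization is nonzero.
\end{proof}

The isomorphism class of $S(\mathbf g,\mathbf g')$ does not change if we conjugate one of the systems, apply an automorphism of $G$ to both, or exchange them.

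\begin{example}\label{ex:nine}
Let $G_9=(\Z/3)^2$, with basis $a,b$. The systems $(a,b)$ and $(-a-b,-a+b)$ have type $(3,3)$ and are disjoint. They define the surface $S_3$ of Example \ref{ex:intro}.
\end{example}

\begin{example}\label{ex:sixteen}
Let
\[
G_{16}=\langle a,b\mid a^2=b^4=1,\ c=[a,b]\text{ is central}\rangle.
\]
The relations imply that $c^2=1$, that $b^2$ is central, and that every element has the form $a^ib^jc^k$. They hold in $(\Z/2)^2\rtimes\Z/4$, where $b$ exchanges the two factors. Hence $|G_{16}|=16$. We have $(ab)^2=b^2c$, and the Frattini subgroup is $\Phi=\langle b^2,c\rangle$. Thus $(a,b)$ and $(ab^2,ab)$ are systems of type $(2,4)$. They are disjoint, since
\begin{align*}
\Sigma(a,b)&=\{1,\ a,\ ac,\ b^{\pm1},\ b^{\pm1}c,\ b^2\},\\
\Sigma(ab^2,ab)&=\{1,\ ab^2,\ ab^2c,\ ab^{\pm1},\ ab^{\pm1}c,\ b^2c\}.
\end{align*}
We denote the resulting surface by $S_2$.
\end{example}

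\begin{theorem}\label{thm:two}
For $p=2,3$, the surface $S_p$ is a locally symmetric $\Z[1/p]$-homology plane of log general type, with properties \textup{(1)--(3)} of Theorem \ref{intro:exist}. The two surfaces are not isomorphic.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:product} and Lemma \ref{lem:hyp}. The surfaces differ because $H_1(S_p,\Z)$ is a nontrivial $p$-group.
\end{proof}

\begin{remark}\label{rem:neg}
The Negativity Conjecture \cite[Conjecture 1.2]{Pel} asserts that $\kappa(K_V+\frac12D)=-\infty$ for a simple normal crossings completion $(V,D)$ of a $\Q$-homology plane. It fails for $S_2$ and $S_3$.

Indeed, the completed curves $\overline Y_{\mathbf g}$ and $\overline Y_{\mathbf g'}$ cover $\PP^1$ with branching orders $(2,4,4)$ or $(3,3,3)$, so they have genus one. The group acts on their product with isolated fixed points. The quotient therefore has torsion canonical class. Its singularities are cyclic quotient singularities of order at most $4$, and they lie outside $S_p$. Let $V$ be its minimal resolution and put $D=V\setminus S_p$. The local picture is toric, so $D$ has simple normal crossings. The discrepancies are $0$, $-\frac13$ or $-\frac12$. Hence $K_V+\frac12D$ is $\Q$-linearly equivalent to an effective divisor.
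\end{remark}

\section{A quotient of a family of marked curves}

We now apply Strategy \ref{strategy} to a non-isotrivial bundle. The map $M_{0,5}\to M_{0,4}$ which forgets the last marking is $\Sym_4$-equivariant. On the target, $\Sym_4$ acts through its quotient by the Klein four-group. Writing $M_{0,4}=\HH/\Gamma(2)$, we identify this quotient with
\[
\Aut(M_{0,4})=\mathrm{PSL}_2(\Z)/\Gamma(2)\cong\Sym_3.
\]

Let $\Lambda$ be the kernel of $\mathrm{PSL}_2(\Z)=\Z/2*\Z/3\to\Z/3$. It is the free product of the three conjugates of $\Z/2$ under $\Z/3$, and it has signature $(2,2,2)$. Its three generators map to the three involutions of $\Sym_3$. So do the transpositions $(12),(13),(14)$, which generate $\Sym_4$. Hence $\Lambda\to\Sym_3$ lifts to a surjection $\rho\colon\Lambda\to\Sym_4$ taking the generators to these transpositions.

Put $Y=\HH/\ker\rho$. Since $\ker\rho\subset\Gamma(2)$, there is a finite \'etale $\Sym_4$-equivariant map $Y\to M_{0,4}$. Define
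\[
Z=Y\times_{M_{0,4}}M_{0,5},\qquad T=Z/\Sym_4.
\]
All of this is defined over $\overline{\Q}$.

\begin{theorem}\label{thm:third}
The surface $T$ is a $\Q$-homology plane of log general type, with properties \textup{(1)--(3)} of Theorem \ref{intro:exist}. It is isomorphic to neither $S_2$ nor $S_3$.
\end{theorem}

\begin{proof}
The nontrivial elements with a fixed point on $Y$ are the transpositions. These act freely on $M_{0,5}$, because an automorphism of $\PP^1$ fixing three markings is the identity. So $\Sym_4$ acts freely on $Z$, and $T$ is smooth and affine.

The map $f\colon Z\to Y$ is a bundle of spheres with four punctures, and $e(Y)=-12$. Thus $e(T)=(-12)(-2)/24=1$. There is an equivariant exact sequence
\[
0\to H^1(Y,\Q)\to H^1(Z,\Q)\to H^0(Y,R^1f_*\Q).
\]
The first term has no invariants since $Y/\Sym_4\cong\A^1$. Residues at the four punctures identify the last term with the sum-zero subspace of the permutation representation $\Q^4$, which has no invariants either. Therefore $b_1(T)=0$. As $Z\to M_{0,5}$ is finite \'etale, Lemmas \ref{lem:acyclic} and \ref{lem:hyp} give the first assertion.

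For the second, consider the volume of the log canonical divisor divided by the Euler characteristic. This ratio is unchanged by finite \'etale covers. It equals $2$ for a product of two hyperbolic curves. It equals $5/2$ for $M_{0,5}$, whose boundary in the quintic del Pezzo surface is linearly equivalent to $-2K$.
\end{proof}

\section{Acyclic quotients of symmetric domains}

In this section $X$ is a locally symmetric smooth affine variety of dimension $n$. We write $X=\Omega/\Gamma$, where $\Omega$ is a bounded symmetric domain. The group $\Gamma$ is torsion-free, since it acts freely on a contractible manifold.

\begin{lemma}\label{lem:polydisc}
We have $\Omega\cong\HH^n$, and $\Gamma$ contains with finite index a product $\Gamma_1\times\dots\times\Gamma_n$ of non-cocompact lattices in $\Aut(\HH)$.
\end{lemma}

\begin{proof}
We first show that $\Gamma$ is a lattice. Let $\Delta$ be the unit disc and let $v$ be an invariant volume form on $\Omega$. By Cauchy's estimates, holomorphic maps $\Delta^n\to\Omega$ have uniformly bounded Jacobian at the origin. Both domains are homogeneous, so the pullback of $v$ under any such map is at most a fixed multiple of the Poincar\'e volume form.

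Choose a simple normal crossings completion of $X$, and apply this bound to the universal covers of charts $(\Delta^*)^r\times\Delta^{n-r}$ at the boundary. The Poincar\'e volume form of such a chart is integrable near the origin. Hence $X$ has finite volume.

A subgroup of finite index in $\Gamma$ is now a product of irreducible lattices $\Gamma_j$ acting on the factors of a decomposition $\Omega=\prod_j\Omega_j$ \cite[Theorem 5.22]{Rag}. Each $\Omega_j/\Gamma_j$ is Stein, since their product is a finite cover of $X$.

Suppose that $\dim\Omega_j\geq2$. Then $\Omega_j/\Gamma_j$ has a normal compactification whose boundary is empty or of codimension at least two. For ball quotients this is due to Siu--Yau and Mok \cite{SY,Mok}. In all other cases $\Gamma_j$ is arithmetic \cite{Mar}, and it is due to Baily--Borel \cite{BB}. So all holomorphic functions on $\Omega_j/\Gamma_j$ are constant, a contradiction. Thus every $\Omega_j$ is a disc, with non-compact quotient.
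\end{proof}

The group $\Gamma\subset\Aut(\HH)\wr\Sym_n$ permutes the factors of $\HH^n$. Let $k_1,\dots,k_r$ be the sizes of the orbits. In the $s$-th orbit choose one factor, and let $\Lambda_s\subset\Aut(\HH)$ be the group induced on it by its stabilizer in $\Gamma$. By Lemma \ref{lem:polydisc}, this is a non-cocompact lattice. Identify each remaining factor in the orbit with the chosen one by means of an element of $\Gamma$. In these coordinates $\Gamma$ is a subgroup of finite index in
\[
W=\prod_{s=1}^r\Lambda_s\wr\Sym_{k_s}.
\]

\begin{proposition}\label{prop:index}
Suppose that $X$ is $\Q$-acyclic. Then $n$ is even, each $\HH/\Lambda_s$ is isomorphic to $\C$, each $\Lambda_s$ has minimal signature, and
\[
[W:\Gamma]=\prod_sL(\Lambda_s)^{k_s}\,k_s!.
\]
\end{proposition}

\begin{proof}
A nonzero homomorphism $\Lambda_s\to\Q$ would extend to $W$ by summing over the coordinates, and would remain nonzero on $\Gamma$. So the non-compact algebraic curve $\HH/\Lambda_s$ has first Betti number zero, and it is $\C$.

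By multiplicativity of Euler characteristics,
\[
1=e(X)=[W:\Gamma]\prod_s\frac{e(\Lambda_s)^{k_s}}{k_s!}.
\]
The right side has sign $(-1)^n$, so $n$ is even.

Put $N=\prod_sL(\Lambda_s)^{k_s}k_s!$. As $\Gamma$ is torsion-free, every finite subgroup of $W$ acts freely on $W/\Gamma$, and its order divides $[W:\Gamma]$. Given a prime $p$, choose cyclic subgroups $C_s\subset\Lambda_s$ whose orders are the $p$-parts of the $L(\Lambda_s)$. The order of $\prod_sC_s\wr\Sym_{k_s}$ is divisible by the $p$-part of $N$. Hence $N$ divides $[W:\Gamma]$, and
\[
1=\frac{[W:\Gamma]}N\prod_s\bigl(L(\Lambda_s)|e(\Lambda_s)|\bigr)^{k_s}
\]
is a product of positive integers. They all equal $1$, and Lemma \ref{lem:sign} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:dim}
Locally symmetric $\Q$-acyclic smooth affine varieties have even dimension, and fall into finitely many homotopy types in each dimension. In dimension at most five they have nonzero first integral homology.
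\end{corollary}

\begin{proof}
For fixed $n$, Proposition \ref{prop:index} leaves finitely many abstract groups $W$. Each is finitely generated, so it has finitely many subgroups of the prescribed index. The homotopy type of the aspherical space $X$ is determined by $\Gamma$.

If $n\leq5$, then $n\leq4$, so the image of $\Gamma$ in $\Sym_n$ is solvable. If this image is nontrivial, then $\Gamma$ has a nontrivial abelian quotient. If it is trivial, then $\Gamma$ surjects onto $\Lambda_1$, with the same conclusion.
\end{proof}

\section{Classification in dimension two}

\subsection{Small groups}

We use the lists of groups of order at most $24$, together with two standard facts. First, the Fitting subgroup of a finite solvable group contains its own centralizer \cite[Theorem 6.1.3]{Gor}. Second, a non-abelian $2$-group whose abelianization has order $4$ is dihedral, semidihedral or generalized quaternion \cite[Theorem 5.4.5]{Gor}. In these groups all elements of order $4$ have the same square. Consequently:
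\begin{itemize}
\item[$(*)$] If a $2$-group of order at least $16$ has two disjoint systems of type $(2,4)$, then its abelianization is $\Z/2\times\Z/4$.
\end{itemize}

\begin{lemma}\label{lem:23}
Let $G$ have a system $\mathbf g$ of type $(2,3)$. Then no system $\mathbf g'$ is disjoint from $\mathbf g$ in any of the following cases:
\begin{enumerate}
\item $|G|=12$ and $\mathbf g'$ has type $(2,2,2)$;
\item $|G|=24$ and $\mathbf g'$ has type $(2,4)$;
\item $|G|\in\{36,72\}$ and $\mathbf g'$ has type $(2,3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the largest normal $3$-subgroup of the solvable group $G$, and put $\overline G=G/O$. The Fitting subgroup of $\overline G$ is a $2$-group of order at most $8$, so its automorphism group has order not divisible by $9$. A Sylow $3$-subgroup of $\overline G$ acts faithfully on it, and hence has order at most $3$. Moreover, $\overline G$ is not a $2$-group: it would then be generated by one involution, although $4$ divides its order.

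Thus $\overline G$ has order $12$ or $24$, and its Sylow $3$-subgroups are not normal. It is therefore one of
\[
\Alt_4,\quad\Sym_4,\quad\Alt_4\times\Z/2,\quad\mathrm{SL}_2(\F_3).
\]
The last group has no system of type $(2,3)$, since its only involution is central. In each of the others, the involutions occurring in such systems lie in one conjugacy class. These classes consist, respectively, of all involutions, of the transpositions, and of the involutions with both coordinates nontrivial.

Two involutions of $G$ with the same image in $\overline G$ are conjugate, by Sylow's theorem in the preimage of the subgroup generated by that image. This proves (3).

In case (1) we have $G=\Alt_4$, where all involutions are conjugate. In case (2) we have $G=\overline G$. This group is generated by $2$-elements, so it is $\Sym_4$. A double transposition and a $4$-cycle generate a $2$-group, so $\mathbf g'$ contains a transposition, as does $\mathbf g$.
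\end{proof}

\begin{lemma}\label{lem:unmixed}
Every surface furnished by Proposition \ref{prop:product} is isomorphic to $S_2$ or $S_3$.
\end{lemma}

\begin{proof}
Suppose first that one system has type $(3,3)$. Then $|G|\in\{6,9,12,18\}$ and $G$ has no quotient of order $2$. This excludes $6$ and $18$. If $|G|=12$, then $G$ is also generated by $2$-elements, so it is perfect, which is impossible.

Hence $G=G_9$ and both systems have type $(3,3)$. The two entries of either system may be exchanged, by applying $x\mapsto1-x$ to the line. If the first system is $(a,b)$, we may thus take the second to be $(\pm(a+b),\pm(a-b))$. Exchanging $a$ and $b$ if necessary, we may assume that the two signs agree. The second system is then $\pm\varphi(a,b)$, where $\varphi(a)=a+b$ and $\varphi(b)=a-b$. Since $\varphi^{-1}=-\varphi$, and
\begin{equation}\label{eq:swap}
S(\mathbf g,\varphi\mathbf g)\cong S(\varphi^{-1}\mathbf g,\mathbf g)\cong S(\mathbf g,\varphi^{-1}\mathbf g),
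\end{equation}
both signs give $S_3$.

Now suppose that neither system has type $(3,3)$. By Lemma \ref{lem:23}, neither has type $(2,3)$. If both have type $(2,2,2)$, then $G=(\Z/2)^2$ and each system contains two of the three involutions, so they are not disjoint. If the types are $(2,2,2)$ and $(2,4)$, then $G$ is dihedral of order $8$. The first system meets both classes of reflections and the second contains a reflection, so again they are not disjoint.

It remains to treat two systems $(a,b)$ and $(a',b')$ of type $(2,4)$, with $|G|=16$. By $(*)$ the commutator subgroup has order $2$, so it is central. Thus $G=G_{16}$, with $a,b$ as in Example \ref{ex:sixteen}. The generators $a',b'$ lie outside $\Phi$. The coset $a\Phi$ consists of involutions, and the elements of $b\Phi$ and $ab\Phi$ have squares $b^2$ and $b^2c$ respectively. Disjointness gives
\[
a'\in\{ab^2,ab^2c\},\qquad b'\in ab\Phi.
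\]
By conjugating the second system we can multiply $a'$ and $b'$ by $c$ independently. So we may assume that it is $(ab^2,ab)$ or $(ab^2c,ab^{-1}c)$. Let $\varphi$ be the automorphism with $\varphi(a)=ab^2$ and $\varphi(b)=ab$. Then $\varphi(ab^2c)=a$ and $\varphi(ab^{-1}c)=b$. The two possibilities are therefore $\varphi(a,b)$ and $\varphi^{-1}(a,b)$, and by \eqref{eq:swap} both give $S_2$.
\end{proof}

The next lemma will exclude groups that exchange the factors of the bidisc.

\begin{lemma}\label{lem:mixed}
Let $\mathbf g$ be a system in $G$ whose type is a minimal signature, and suppose that $|G|=2L(\Lambda)^2$. If $\varphi\in\Aut(G)$ and $\varphi^2$ is inner, then $\mathbf g$ and $\varphi\mathbf g$ are not disjoint.
\end{lemma}

\begin{proof}
Assume that they are disjoint. Type $(2,3)$ is excluded by Lemma \ref{lem:23}(3). Type $(3,3)$ is excluded because a group of order $18$ has a quotient of order $2$.

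For type $(2,2,2)$, the group is dihedral of order $8$ or is $(\Z/2)^3$. In the first case both systems meet both classes of reflections, contrary to disjointness. In the second case $\varphi^2=1$, so $\varphi$ fixes at least four elements. But the entries of $\mathbf g$ and $\varphi\mathbf g$ are six distinct elements moved by $\varphi$.

Finally let $\mathbf g=(a,b)$ have type $(2,4)$, so that $|G|=32$. By $(*)$ we have $G/G'\cong\langle a\rangle\times\langle b\rangle$ and $|G'|=4$. The normal closure of $a$ is $N=\langle a\rangle G'$. It has order $8$ and is generated by involutions, so it is elementary abelian or dihedral.

The conjugacy class of $a$ generates $N$, lies in $aG'$, and has size a power of $2$. It has at least three elements if $N$ is elementary abelian, and it contains both classes of reflections if $N$ is dihedral. Hence it equals $aG'$. Applying $\varphi$, the class of $\varphi(a)$ is the coset $\varphi(a)G'$. In $G/G'$ this coset has order $2$, is not a square, and differs from $aG'$. So it is $ab^2G'$.

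In particular $ab^2$ is an involution, and therefore $b^2$ is central. Write $x^b=b^{-1}xb$. Then $N=\langle a,a^b\rangle$ is dihedral, and conjugation by $b$ exchanges $a$ and $a^b$. It thus inverts the rotations of $N$ and exchanges its two classes of reflections.

The element $\varphi(b)$ has order $4$ in $G/G'$, so $\varphi(b)=b^{\pm1}x$ with $x\in N$, and
\[
\varphi(b)^2=b^2\,x^b\,x.
\]
If $x$ is a rotation, this equals $b^2$, contrary to disjointness. If $x$ is a reflection, then $x^bx$ has order $4$, so $\varphi(b)$ has order $8$. This is also impossible.
\end{proof}

\subsection{Proof of the classification}

\begin{theorem}\label{thm:class}
A locally symmetric $\Q$-homology plane $X$ is isomorphic to $S_2$ or $S_3$.
\end{theorem}

\begin{proof}
Write $X=\HH^2/\Gamma$ with $\Gamma\subset W$ as in Proposition \ref{prop:index}. Let $\Gamma^0\subset\Gamma$ be the subgroup preserving each factor. Its projections $\Lambda,\Lambda'$ have minimal signature. By Goursat's lemma, $\Gamma^0$ is the fiber product of two surjections
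\[
\rho\colon\Lambda\to G,\qquad\rho'\colon\Lambda'\to G,
\qquad\text{where }|G|=[\Lambda\times\Lambda':\Gamma^0]=[W:\Gamma].
\]
Since $\Gamma^0$ is torsion-free, these surjections define disjoint systems $\mathbf g,\mathbf g'$.

Suppose that $\Gamma\neq\Gamma^0$. Then $\Lambda'=\Lambda$ and $|G|=2L(\Lambda)^2$. By our choice of coordinates, $\Gamma$ contains an element $(z,w)\mapsto(hw,z)$ with $h\in\Lambda$. Conjugation by it preserves $\Gamma^0$ and is given by
\[
(\lambda,\lambda')\longmapsto(h\lambda'h^{-1},\lambda).
\]
Taking $\lambda'=1$ gives $\ker\rho\subset\ker\rho'$. So $\rho'=\varphi\rho$ for some $\varphi\in\Aut(G)$. For any $(\lambda,\lambda')\in\Gamma^0$ we then have
\[
\rho(h\lambda'h^{-1})=\varphi\rho(\lambda)=\varphi^2\rho(\lambda').
\]
Thus $\varphi^2$ is inner, which contradicts Lemma \ref{lem:mixed}.

Hence $\Gamma=\Gamma^0$ and $|G|=L(\Lambda)L(\Lambda')$. By Lemma \ref{lem:unmixed}, $X$ is biholomorphic to $S_2$ or $S_3$. It remains to see that the biholomorphism is algebraic. By the Riemann existence theorem, the $G$-cover of $X$ which is biholomorphic to $Y_{\mathbf g}\times Y_{\mathbf g'}$ is a variety, finite \'etale over $X$. A holomorphic map from a smooth variety to a hyperbolic algebraic curve is a morphism, by the big Picard theorem \cite[Section 6.3]{Kob}. So this cover is equivariantly isomorphic to the product, and we pass to the quotients.
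\end{proof}

In particular, the aspherical surface $T$ is not locally symmetric.

\section{A construction in every even dimension}\label{sec:higher}

Let $n$ be even, and let $Y$ be the curve $s^3+t^3=1$. An element $(u,v)\in\F_3^n\times\F_3^n$ acts on $Y^n$ by
\[
(s_i,t_i)\longmapsto(\zeta^{u_i}s_i,\ \zeta^{v_i}t_i),\qquad 1\leq i\leq n.
\]
Let $M$ be a block upper triangular $n\times n$ matrix over $\F_3$, all of whose diagonal blocks equal
\[
\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\]
There are $3^{n(n-2)/2}$ such matrices. Put
\[
G_M=\{(u,Mu):u\in\F_3^n\},\qquad X_M=Y^n/G_M.
\]

\begin{theorem}\label{thm:higher}
The variety $X_M$ is smooth, affine and $\Z[1/3]$-acyclic. It has universal cover $\HH^n$ and properties \textup{(1)--(3)} of Theorem \ref{intro:exist}. Each isomorphism class arises from at most $2^n n!$ matrices $M$.
\end{theorem}

\begin{proof}
\emph{Freeness.} An element $(u,v)$ has a fixed point on $Y^n$ only if $u_iv_i=0$ for all $i$. Suppose that $u\neq0$ and $v=Mu$, and let $(x,y)$ be the last nonzero block of $u$. The corresponding block of $v$ is $(x+y,x-y)$. The equations $x(x+y)=y(x-y)=0$ have no nonzero solution over $\F_3$. So the action is free, and Lemma \ref{lem:hyp} applies.

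\emph{Acyclicity.} The quotient of $Y$ by either coordinate subgroup of $\F_3^2$ is $\A^1$. Hence a character of $\F_3^2$ which occurs in $H^1(Y,\C)$ has both coordinates nonzero. By the K\"unneth formula, if a character $(\alpha,\beta)\in\F_3^n\times\F_3^n$ occurs in $H^k(Y^n,\C)$, then $\alpha$ and $\beta$ have the same support, of size $k$.

This character is trivial on $G_M$ exactly when $\alpha=-M^{\mathsf T}\beta$. Suppose that this holds and that $k>0$. Let $(x,y)$ be the first nonzero block of $\beta$. The corresponding block of $\alpha$ is $-(x+y,x-y)$. If exactly one of $x,y$ vanishes, then neither entry of this block does. If neither of $x,y$ vanishes, then $x=\pm y$, so one entry does. In both cases the supports differ, a contradiction. Thus $H^k(Y^n,\C)^{G_M}=0$ for $k>0$, and Lemma \ref{lem:acyclic}(2) applies.

\emph{Counting.} Let $\Lambda$ be the lattice of signature $(3,3)$. The group $\Gamma_M=\pi_1(X_M)$ is the preimage of $G_M$ in $\Lambda^n$, so it is normal in $\Lambda^n$. Each row of $M$ has a nonzero off-diagonal entry, so $\Gamma_M$ projects onto each factor $\Lambda$.

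An isomorphism $X_M\cong X_{M'}$ lifts to an automorphism of $\HH^n$ conjugating $\Gamma_M$ to $\Gamma_{M'}$. This automorphism normalizes the product $\Lambda^n$ of the projections, so it lies in $\widetilde\Lambda\wr\Sym_n$, where $\widetilde\Lambda$ is the normalizer of $\Lambda$ in $\Aut(\HH)$. The group $\widetilde\Lambda/\Lambda$ acts faithfully on $\C$ and preserves $\{0,1\}$, so it has order at most $2$. Therefore $\Gamma_M$ has at most $2^n n!$ conjugates under $\widetilde\Lambda\wr\Sym_n$. Since $\Gamma_{M'}$ determines $M'$, the bound follows.
\end{proof}

Together with Lemma \ref{lem:polydisc} and Corollary \ref{cor:dim}, this proves Theorem \ref{intro:higher}.

\end{document}
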